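\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amsthm,amssymb,enumerate}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Es}{\mathbf{E}_\sigma}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SN}{\mathbb{S}_N}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\Im}{\mathop{\rm Im}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\theoremstyle{plain}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem{Pro}[The]{Proposition}
\numberwithin{equation}{section}

\title{Kac's Program for Sheared Maxwell Collisions:\\ Energy Condensation and the Brunet--Derrida Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

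\begin{document}
\maketitle

\begin{abstract}
We study Kac's $N$-particle system in dimension $d$, with cut-off Maxwell collisions, driven by a linear flow $\dot v=Av$ such as uniform shear. Kac's program predicts that for large $N$ the system heats up at the rate $\beta$ given by the Boltzmann equation. We decide, for every matrix $A$, whether this is true. The answer depends on an exponent $p=p(A)$. If $p>2$, the almost sure heating rate is $\beta$ up to a negative power of $N$, and the thermostatted steady states have a moment of order $>2$ bounded uniformly in $N$. If $p<2$, which is the case for strong shear, the limits $N\to\infty$ and $t\to\infty$ do not commute. The energy of the steady states condenses on a vanishing fraction of the particles, and the heating rate is
\[
\beta_*-\frac{\pi^2p\,\Lambda''(p)}{2(\log N)^2}+O\Big(\frac{\log\log N}{(\log N)^3}\Big),\qquad \beta_*<\beta ,
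\]
where $\Lambda$ is a principal eigenvalue of the linearized problem. At shear rate $K$, Truesdell's exact formula gives $\beta\asymp K^{2/3}$, whereas $\beta_*=O(\log K)$. The results hold for every initial configuration.
\end{abstract}

\tableofcontents

\section{Summary and contents}

\subsection{Summary}
Kac's program asks whether an $N$-particle collision process and its Boltzmann equation behave alike at large times, uniformly in $N$. For Maxwell collisions, Rousset \cite{R1,R2} obtained an $N$-uniform trend to equilibrium from $N$-uniform bounds on velocity moments of order $>2$. He also showed that his inequality cannot do without such moments. In an isolated gas they are propagated from the initial data \cite{CF}, so the obstruction never appears by itself. We show that in a driven gas it can, and we determine when it does.

Let $V_t=(V_{t,1},\dots,V_{t,N})$ be Kac's system, with velocities following $\dot v=Av$ between collisions. Write $\av{\,\cdot\,}$ for the average over particles, and take $\av{V_t}=0$. Collisions conserve energy, so that
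\begin{equation}\label{eq:heat}
\frac12\frac{\d}{\d t}\log\av{|V_t|^2}=\frac{\av{V_t\cdot AV_t}}{\av{|V_t|^2}} .
\end{equation}
We call the time average of \eqref{eq:heat} the \emph{heating rate}. For a shear flow it is the shear rate times the normalized shear stress, so it measures the viscosity.

For the Boltzmann equation the heating rate $\beta$ is an eigenvalue of a closed system for the second moments. The same number governs $\E\av{|V_t|^2}$ for every $N$. We prove that the almost sure rate converges instead to
\[
\beta_*=\min_{0<z\le2}\frac{\Lambda(z)}{z},\qquad\text{while}\qquad \beta=\frac{\Lambda(2)}2 .
\]
Here $\Lambda(z)$ is the growth exponent of $z$-homogeneous functions under the linearized equation. Theorem~\ref{th:rate} gives the speed of this convergence, with the sharp constant when $\beta_*<\beta$. Theorem~\ref{th:steady} shows that the same threshold decides whether steady states have $N$-uniform moments of order $>2$.

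The proof reads the empirical characteristic function as a noisy front in the variable $x=-\log|\xi|$. This function is complex valued, and its equation does not preserve order. Three real quantities take its place.
\begin{description}
\item[Lower bound] The Galilean invariant $1-|\ph|^2$ is a supersolution of a monotone equation of KPP type, with a noise of variance $O(1/N)$.
\item[Upper bound, bulk] The modulus $|1-\ph|$ is a subsolution of the linearized equation, up to noise.
\item[Upper bound, tip] Where the noise is too large, we use the expectation of $\Re(1-\ph)$. The two upper bounds match because the linearized equation damps odd functions.
\end{description}

The results have three limitations. We assume Grad's cut-off. At the threshold $p=2$ we only bound the correction by $O((\log N)^{-2})$. We do not prove that there is a single transition as the shear rate increases.

\subsection{Contents}
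Section~\ref{sec:res} reviews earlier work, states the results and treats uniform shear. Section~\ref{sec:facts} collects the Fourier identities and the linear theory. The heating rate is bounded from below in Section~\ref{sec:low} and from above in Section~\ref{sec:up}. Section~\ref{sec:steady} deals with steady states.

\section{Context and results}\label{sec:res}

\subsection{Context}
\begin{description}
\item[Kac's program] The program goes back to \cite{Kac}. For isolated gases, time-uniform propagation of chaos or $N$-uniform relaxation is proved in \cite{MM,R1,R2,CF}, and in \cite{FLW} for the Landau equation. In these works the two limits commute. Propagation of chaos for a kinetic model with a Gaussian thermostat is proved in \cite{BCELM}.
\item[Shear flow] Truesdell \cite{Tru} computed $\beta$ for uniform shear; see \cite{GS} for the physical literature. For small $A$, self-similar solutions of the kinetic equation are constructed and shown to be stable in \cite{JNV,BNV,DL,Kep}. Kinetic asymptotics under strong shear are studied in \cite{NV}. I know of no earlier result on the large time limit of the sheared particle system.
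\item[Freezing] The formula $\min_z\Lambda(z)/z$ is familiar from polymers on trees \cite{DS}. It is predicted in \cite{CD} for Lyapunov exponents of large sparse random matrices. Its analogue for scalar kinetic equations, with $N=\infty$, is proved in \cite{BKM}.
\item[Fronts with $N$ particles] The $(\log N)^{-2}$ correction, and its explanation by a sine profile on a strip, are due to Brunet and Derrida \cite{BD}. It was proved for branching walks with selection in \cite{BG}, and for the noisy KPP equation in \cite{MMQ}. These are the closest rigorous results, and both concern order-preserving scalar models. The correction was invoked in kinetic theory in \cite{vZ}, for a model of Lyapunov exponents. Our error term has the order of the next correction predicted in \cite{BDMM}.
\item[Borrowed tools] We use Bobylev's identity \cite{Bob}, and the domination of the collision operator by its linearization, as in \cite{BNV}. The eigenfunctions are built by duality, as is done for random matrix products in \cite{GL}.
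\end{description}

\subsection{Particle systems}
Let $d\ge2$, let $A$ be a real $d\times d$ matrix with operator norm $|A|$, and put $B=A^T$. Let $\d\sigma$ be the uniform probability on the unit sphere. The angular kernel $b$ is measurable and satisfies
\[
b_0\le b\le 1/b_0\quad\text{for some }b_0>0,\qquad \int b(e\cdot\sigma)\,\d\sigma=1\quad(|e|=1).
\]
Between collisions, $\dot V_i=AV_i$. Each unordered pair of particles collides at rate $1/N$. Its velocities $(v,v_*)$ then become
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma,
\]
where $\sigma$ has law $b\big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\big)\d\sigma$. We denote the generator by $\G$. For two-body observables, $\av{o(v,v_*)}=N^{-2}\sum_{i,j}o(v_i,v_j)$.

The initial condition lies on Kac's sphere
\[
\SN=\{v\in(\R^d)^N:\ \av{v}=0,\ \av{|v|^2}=1\}.
\]
The dynamics commutes with multiplication by positive scalars. Hence $V_t/\av{|V_t|^2}^{1/2}$ is a Markov process on $\SN$, the system with a Gaussian isokinetic thermostat. Its invariant laws are called \emph{steady states}. They exist, since the process is Feller and $\SN$ is compact.

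\subsection{Kinetic equations}
For $\xi\ne0$ put $\xi^\pm=(\xi\pm|\xi|\sigma)/2$, where $\sigma$ has law $b(\sigma\cdot\xi/|\xi|)\d\sigma$. Write $\Es$ for the average over $\sigma$, and $g^\pm=g(\xi^\pm)$. Define
\[
Jg=\Es[g^++g^-],\qquad P_tg(\xi)=e^{-t}g(e^{tB}\xi).
\]
If $f_t$ solves the Boltzmann equation $\partial_tf+{\rm div}(Avf)=Q(f,f)$, then $u=1-\hat f$ solves
\begin{equation}\label{eq:boltz}
u_t=P_tu_0+\int_0^tP_{t-s}\Es[u_s^++u_s^--u_s^+u_s^-]\,\d s .
\end{equation}
The linearization at $u=0$ is the positive semigroup
\[
T_t=P_t+\int_0^tP_{t-s}JT_s\,\d s,\qquad\text{with generator }\ \mathcal L=B\xi\cdot\nabla+J-1 .
\]
By Lemma~\ref{lem:eig} below, for $z>0$ the limit
\[
\Lambda(z)=\lim_{t\to\infty}\frac1t\log T_t[\,|\cdot|^z\,](\xi)
\]
exists and does not depend on $\xi\neq0$. Moreover there is a unique $p\in(0,\infty]$ such that $\Lambda(z)/z$ is strictly decreasing on $(0,p)$ and strictly increasing on $(p,\infty)$. If $p<\infty$, then $\Lambda''(p)>0$. We set
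\[
\beta=\Lambda(2)/2,\qquad \beta_*=\min_{0<z\le2}\Lambda(z)/z .
\]
Thus $\beta_*<\beta$ if and only if $p<2$.

For centered data of finite energy, the quadratic form $q_t(\xi)=\int(\xi\cdot v)^2\d f_t$ equals $T_tq_0$. The energy of every such solution other than $\delta_0$ is therefore of order $e^{2\beta t}$, whatever the value of $p$.

\subsection{Results}
Throughout, $L=\log N$ and $N$ is large. The positive constants $c,C,\kappa$ depend only on $d,b,A$.

\begin{The}[Heating rate]\label{th:rate}
There are numbers $\lambda_N^\pm$ such that, for every $V_0\in\SN$, almost surely
\[
\lambda_N^-\le\liminf_{t\to\infty}\frac{\log\av{|V_t|^2}}{2t}\le\limsup_{t\to\infty}\frac{\log\av{|V_t|^2}}{2t}\le\lambda_N^+ ,
\]
and the following holds.
\begin{enumerate}[(i)]
\item If $p>2$, then $\lambda_N^-=\beta-N^{-\kappa}$ and $\lambda_N^+=\beta$.
\item If $p=2$, then $\lambda_N^-=\beta-CL^{-2}$ and $\lambda_N^+=\beta$.
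\item If $p<2$, then
\[
\lambda_N^\pm=\beta_*-\frac{\pi^2p\,\Lambda''(p)}{2L^2}+O\Big(\frac{\log L}{L^3}\Big).
\]
\end{enumerate}
\end{The}

In particular, the large $N$ limit of the heating rate is the heating rate of the Boltzmann equation if and only if $p\ge2$.

\begin{The}[Steady states]\label{th:steady}
For each $N$, let $\pi_N$ be any steady state.
\begin{enumerate}[(i)]
\item If $p>2$, there is $z>2$ such that $\sup_N\int\av{|v|^z}\d\pi_N<\infty$.
\item If $p<2$, then $\av{1\wedge|v|^2}\to0$ in $\pi_N$-probability. The empirical measure thus tends to $\delta_0$ although its energy is $1$, and $\int\av{|v|^z}\d\pi_N\to\infty$ for every $z>2$.
\end{enumerate}
\end{The}

\subsection{A counter-example: strong shear}
Let $\bar b=\int(1-(e\cdot\sigma)^2)\,b(e\cdot\sigma)\,\d\sigma$ and $\vartheta=\bar b\,d/(2d-2)$.

\begin{Pro}\label{pro:shear}
If $|A|<\bar b/16$, then $p>2$. For the shear flow $Av=Kv^{(2)}e_1$ with $K\ge2$, where $v^{(2)}$ is the second coordinate,
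\[
2\beta(2\beta+\vartheta)^2=\frac{2\vartheta K^2}{d},\qquad \beta_*\le\frac12+(2e-1)\log K .
\]
Hence $p<2$ for large $K$. For $d=3$ and $b=1$, this holds for all $K\ge1000$.
\end{Pro}

\begin{proof}
If $g$ is smooth, positive and $z$-homogeneous, and $\mathcal Lg\le ag$, then $\Lambda(z)\le a$. The same holds with both inequalities reversed. Taking $g=|\xi|^4$ and $g=|\xi|^2$ gives $\Lambda(4)\le4|A|-\bar b/2$ and $\Lambda(2)\ge-2|A|$. If $|A|<\bar b/16$, then $\Lambda(4)/4<\Lambda(2)/2$, so $p>2$.

By Lemma~\ref{lem:eig}, the eigenfunction for $z=2$ is a positive definite form $\xi\cdot S\xi$. Its equation reads
\[
2\beta S=AS+SA^T-\vartheta\,(S-d^{-1}\Tr S\;\Id).
\]
For shear this gives $(2\beta+\vartheta)S_{22}=\vartheta\,\Tr S/d$, $(2\beta+\vartheta)S_{12}=KS_{22}$ and $\beta\,\Tr S=KS_{12}$. Truesdell's cubic equation follows.

Now let $\|\xi\|^2=K^2\xi_1^2+\xi_2^2+\dots+\xi_d^2$. Then $B\xi\cdot\nabla\log\|\xi\|=K\xi_1\xi_2/\|\xi\|^2\le1/2$, and $\|\xi^\pm\|\le K\|\xi\|$. Taking $g=\|\xi\|^z$ gives $\Lambda(z)\le z/2+2K^z-1$. Choose $z=1/\log K$.

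For $d=3$ and $b=1$ we have $\vartheta=1/2$, so $\beta\ge\frac12(K^2/3)^{1/3}-\frac14$. At $K=1000$ this exceeds $34$, while the bound on $\beta_*$ is below $32$. The gap increases with $K$.
\end{proof}

By \eqref{eq:heat}, the time-averaged normalized shear stress of a large particle system is at most of order $K^{-1}\log K$. The Boltzmann equation gives the order $K^{-1/3}$.

\section{Standard notation and facts}\label{sec:facts}

We write $\xi=e^{-x}n$ with $|n|=1$, and $a_+=\max(a,0)$. The measure $T_t(\xi,\cdot)$ has mass $e^t$ and is carried by $\{|\eta|\le e^{|A|t}|\xi|\}$. In particular $T_1|\xi|^z\le C|\xi|^z$, locally uniformly in $z\ge0$.

We often use the following form of Gronwall's lemma, which is proved by iteration. Let $F$ be a finite sum of nonnegative multiples of powers $|\xi|^z$, $0\le z\le4$, and let $g$ be locally bounded. Then
\begin{equation}\label{eq:gron}
g_t\le P_tg_0+\int_0^tP_{t-s}Jg_s\,\d s+F\quad(0\le t\le1)\qquad\Longrightarrow\qquad g_1\le T_1g_0+CF .
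\end{equation}

\subsection{The empirical characteristic function}
The reflection that exchanges the directions of $\xi$ and $v-v_*$ gives Bobylev's identity:
\begin{equation}\label{eq:bob}
\xi\cdot v'\quad\text{has the same law as}\quad\xi^+\cdot v+\xi^-\cdot v_* .
\end{equation}
From now on,
\[
\ph_t(\xi)=\av{e^{i\xi\cdot V_t}},\qquad u=1-\ph,\qquad w=1-|\ph|^2=\av{1-\cos\xi\cdot(V-V_*)} .
\]
Note that $0\le w\le2\Re u$ and $w\le|\xi|^2\av{|V|^2}$.

By \eqref{eq:bob}, $\G\ph=B\xi\cdot\nabla\ph+\Es[\ph^+\ph^-]-\ph$. The jumps of $\ph(\xi)$ have modulus at most $4/N$. The rate $\Gamma(\ph)$ of its predictable quadratic variation satisfies, again by \eqref{eq:bob},
\begin{equation}\label{eq:gamma}
\Gamma(\ph)\le\frac2N\av{\Es|e^{i\xi\cdot v'}-e^{i\xi\cdot v}|^2}=\frac4N\Es[w^-]\le\frac4NJw .
\end{equation}
Dynkin's formula for $s\mapsto P_{t-s}u_s(\xi)$ therefore gives
\begin{equation}\label{eq:mild}
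u_t=P_tu_0+\int_0^tP_{t-s}\Es[u_s^++u_s^--u_s^+u_s^-]\,\d s+m_t .
\end{equation}
For fixed $(t,\xi)$, the term $m_t(\xi)$ is the final value of a centered martingale. Its bracket grows at rate at most $\frac4NP_{t-s}Jw_s(\xi)$.

\subsection{The linearized semigroup}

\begin{Lem}\label{lem:minor}
There are $\delta>0$ and an annulus $\mathcal A$ centered at $0$ such that
\[
T_1(\xi,\cdot)\ge\delta\,{\rm Unif}\big(a(\xi)\mathcal A\big)\qquad(\xi\neq0),
\]
where $c|\xi|\le a(\xi)\le C|\xi|$.
\end{Lem}

\begin{proof}
Let $|\xi|=1$. Two consecutive jumps of type $+$ lead to $\eta=(\xi'+|\xi'|\sigma_2)/2$, where $\xi'=(\xi+\sigma_1)/2$. At $\sigma_1\perp\xi$ and $\sigma_2=(\xi-\sigma_1)/\sqrt2$ we have $\eta=\xi/2$. The map $(\sigma_1,\sigma_2)\mapsto\eta$ is a submersion there. Indeed, variations of $\sigma_2$ span $\sigma_2^\perp$, and moving $\sigma_1$ in the direction $\xi$ changes $\eta\cdot\sigma_2$ at rate $\sqrt2/4$.

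This persists when short free flights are inserted around the jumps. Since $b\ge b_0$, there is $r>0$ such that, for every small $s$, $T_s(\xi,\cdot)$ dominates $c(s)$ times Lebesgue measure on the ball of center $\xi/2$ and radius $r$.

Each such step can turn the direction by a fixed angle. By homogeneity, there is an integer $j$, independent of $s$, such that $T_{js}(\xi,\cdot)$ dominates a multiple of Lebesgue measure on an annulus around the sphere of radius $2^{-j}$. Take $s\le1/j$ and use $T_1\ge P_{1-js}T_{js}$.
\end{proof}

\begin{Lem}\label{lem:eig}
\begin{enumerate}[(i)]
\item For $z>0$ there are a real number $\Lambda(z)$ and a function $h_z(\xi)=\int|\xi\cdot v|^z\mu_z(\d v)\asymp|\xi|^z$ with $T_th_z=e^{\Lambda(z)t}h_z$. There is also a probability $\nu_z\ge c\,\d\sigma$ on the sphere such that $\nu_z(T_tg)=e^{\Lambda(z)t}\nu_z(g)$ for continuous $z$-homogeneous $g$.
\item Near each point of $(0,\infty)$, $\Lambda$ and $h_z=e^{-zx}r_z(n)$ extend holomorphically in $z$, with $r_z$ continuous on the sphere and suitably normalized. The relation $T_th_z=e^{\Lambda(z)t}h_z$ remains true.
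\item We have $\Lambda(z)/z\to\infty$ as $z\to0$, and $\Lambda''>0$ at every critical point of $\Lambda(z)/z$. So there is at most one critical point, and it is a minimum.
\end{enumerate}
\end{Lem}

\begin{proof}
(i) Identify $z$-homogeneous functions with functions on the sphere. Let $T'$ be the semigroup defined with $A$ in place of $B$. Apply \eqref{eq:bob} with $v_*=0$, and its analogue for $v'_*$, to each term of the series defining $T_t$. This gives
\[
T_t\big[\eta\mapsto|\eta\cdot v|^z\big](\xi)=T'_t\big[y\mapsto|\xi\cdot y|^z\big](v).
\]
By the Schauder--Tychonoff theorem, some probability $\mu_z$ on the sphere satisfies $\mu_zT_1'=e^{\Lambda(z)}\mu_z$. Then $T_1h_z=e^{\Lambda(z)}h_z$, and $h_z>0$ on the sphere by Lemma~\ref{lem:minor}.

By the same lemma, the Markov operator $g\mapsto e^{-\Lambda(z)}T_1(h_zg)/h_z$ satisfies Doeblin's condition. So $e^{-j\Lambda(z)}T_j$ converges exponentially fast, in operator norm, to a projection of rank one. This gives $\nu_z$. Since $T_t$ commutes with $T_1$, the relations hold for all $t$.

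(ii) On the sphere, the generator is a fixed vector field plus a bounded operator which is holomorphic for $\Re z>0$. By (i), $\Lambda(z)$ is an isolated simple eigenvalue. The claim follows from analytic perturbation theory \cite[Ch.~VII]{Kato}. For nearby real $z$ the perturbed eigenfunction is positive, so its eigenvalue is indeed $\Lambda(z)$.

(iii) Testing with $|\xi|^z$ gives $\liminf_{z\to0}\Lambda(z)\ge1$. Let $z_0$ be a critical point. Subtracting a multiple of $\Id$ from $A$ subtracts a linear function from $\Lambda$, so we may assume $\Lambda(z_0)=\Lambda'(z_0)=0$. Differentiating twice at $z_0$ gives
\[
T_1\partial_z^2h=\partial_z^2h+\Lambda''(z_0)h .
\]
Moreover $\partial_z^2h/h=(x-\partial_zr/r)^2+\chi(n)$ with $\chi$ continuous. The function $g=\partial_z^2h-(\min\chi)h$ is nonnegative, is positive almost everywhere, and vanishes at some $\xi\ne0$. At that point $\Lambda''(z_0)h=T_1g$, which is positive by Lemma~\ref{lem:minor}.
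\end{proof}

\subsection{Frames and blocks}
Replacing $A$ by $A-\gamma\,\Id$ multiplies $V_t$ by $e^{-\gamma t}$ and leaves $h_z$ unchanged. We then say that we work \emph{in the frame $\gamma$}. There, $T_1h_z=e^{\Lambda(z)-\gamma z}h_z$. We only use $\gamma\in[\beta_*-1,\beta]$, and all constants are uniform in this range.

\begin{Lem}\label{lem:block}
Suppose that, in the frame $\gamma$ and for every $V_0\in\SN$,
\[
\P\big(\log\av{|V_{t_N}|^2}\ge-a_N\big)\ge1-q_N ,
\]
where $a_N\ge0$. Then one can take $\lambda_N^-=\gamma-C(a_N/t_N+q_N)$. If instead $\log\av{|V_{t_N}|^2}\le a_N$ with probability at least $1-q_N$, one can take $\lambda_N^+=\gamma+C(a_N/t_N+q_N)$.
\end{Lem}

\begin{proof}
By \eqref{eq:heat}, the logarithm of the energy is Lipschitz in time. Consider its increments over consecutive blocks of length $t_N$. They are bounded by $Ct_N$. By scaling and the Markov property, their conditional means are at least $-a_N-Ct_Nq_N$ in the first case, and at most $a_N+Ct_Nq_N$ in the second. Apply the strong law for bounded martingale differences.
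\end{proof}

In a frame slightly slower than $\beta_*$, the linearized equation has oscillating stationary solutions.

\begin{Lem}\label{lem:osc}
Let $p\le2$. For small $k>0$ there are $s=\Lambda''(p)k^2/(2p)+O(k^3)$ and $a=O(k^2)$ with the following property. For each $x_0\in\R$ there is, in the frame $\beta_*-s$, a real function $H$ with $T_1H=H$ and
\[
H=e^{-ax}h_p\,\big(\sin k(x-x_0)+O(k)\big)
\]
uniformly in $\xi$ and $x_0$. For $0\le y\le2\pi/k$,
\begin{equation}\label{eq:tail}
T_1\big((|H|+h_p)\one_{x\ge y}\big)\le Ce^{p(x-y)/2}h_p .
\end{equation}
\end{Lem}

\begin{proof}
Near $p$ we have $\Lambda(z)-\beta_*z=\frac12\Lambda''(p)(z-p)^2(1+O(z-p))$. Take square roots and apply the inverse function theorem. The equation $\Lambda(z)=(\beta_*-s)z$ has a root
\[
z=p+i\sqrt{2ps/\Lambda''(p)}+O(s),
\]
analytic in $\sqrt s$. Write $z=p+a+ik$, use $k$ as the parameter, and set $H=-\Im(e^{ikx_0}h_z)$. Since $r_z=r_p(1+O(k))$, it has the stated form.

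Finally, $(|H|+h_p)\one_{x\ge y}\le Ce^{-py/2}|\xi|^{p/2}$, which gives \eqref{eq:tail}.
\end{proof}

\section{Lower bounds on the heating rate}\label{sec:low}

\subsection{Spreading the energy}
Initially, almost all the energy may sit on one particle. Then $w$ can be of order $1/N$, which is the size of the noise. A crude argument leaves this regime.

\begin{Lem}\label{lem:start}
There are $C_0,c_0>0$ and a time $t_0\le CL$ such that, for all $V_0\in\SN$ and $|\xi|\ge e^{C_0L^2}$,
\[
\P\big(w_{t_0}(\xi)<c_0\big)\le C/N .
\]
\end{Lem}

\begin{proof}
Each event used below has probability at least $1-C/N$.

\emph{Marking.} Put $a=e^{-2|A|L}/2$. Up to time $2L$, the energy is at least $4a^2$, so some two particles are at distance at least $2a$. Every other particle is at distance at least $a$ from one of these two. Collisions with relative speed at least $a$ thus occur at rate at least $1/2$, and one occurs before time $2L$.

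Mark its two particles. Afterwards, mark every particle that collides with a marked one. The number of marked particles is a pure birth process with rates $j(N-j)/N\ge1/2$, whose inverses have sum $O(L)$. An exponential moment bound shows that all particles are marked by a deterministic time $t_1\le CL$.

Define depths $l_i$, initially $0$, by replacing both $l_i$ and $l_j$ with $\max(l_i,l_j)+1$ when $i$ and $j$ collide. Since $\E\sum_ie^{l_i}\le Ne^{2et}$, all depths are at most $CL$ at time $t_1$.

\emph{Separation.} Consider a collision of $v,v_*$ and a third velocity $y$. For $\eta<1/3$,
\[
\P\big(|v'-y|<\eta\,{\rm diam}\{v,v_*,y\}\big)\le C\eta ,
\]
and likewise for $v'_*$. Indeed, the event is empty if $y$ is at distance at least $|v-v_*|$ from the midpoint of $v$ and $v_*$. Otherwise it confines $\sigma$ to a ball of radius $3\eta$. Take $\eta=N^{-4}$. By a union bound, this event occurs for no collision and no third particle before time $t_1$.

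By induction over collisions,
\[
|V_{t,i}-V_{t,j}|\ge a\,e^{-|A|t}\eta^{\,l_i+l_j}\qquad\text{whenever $i$ is marked and $j\ne i$.}
\]
The bound holds just after the first marking. Suppose later that $i,j$ collide, and that one of $i,j$ and a third particle $m$ is marked. Then the diameter of the three velocities obeys the bound with exponent $\max(l_i,l_j)+l_m$, and the collision costs one more factor $\eta$. The distance between $i$ and $j$ is unchanged. So at time $t_1$ all mutual distances are at least $e^{-CL^2}$.

\emph{Conclusion.} Let $t_0=t_1+1$. Call a collision in $(t_1,t_0]$ isolated if its particles have no other collision in this interval. The number of isolated collisions has mean at least $cN$. Adding a collision changes it by at most $2$, so its variance is at most $CN$ by the Poincar\'e inequality for Poisson processes. Hence there are at least $cN/2$ of them.

Condition on everything except their directions $\sigma$, which are then independent. Each isolated collision contributes to $N\ph_{t_0}(\xi)$ two terms whose sum has modulus $2|\cos(\zeta\cdot\sigma)|$. Here $|\zeta|\ge1$ if $C_0$ is large. Since $b\ge b_0$, this modulus has mean at most $2-c$. Chebyshev's inequality gives $|\ph_{t_0}(\xi)|\le1-c'$ with $c'>0$.
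\end{proof}

\subsection{A noisy KPP inequality}

\begin{Lem}\label{lem:step}
Let $8/N\le\eps\le1/24$ and $0<z\le2$. If $0\le g\le w_0$ and $g\le\eps\,(1\wedge|\xi|^z)$, then
\[
\E\,(T_1g-w_1)_+\le C\Big(\eps^2|\xi|^z+\frac1{\eps N}\Big).
\]
\end{Lem}

\begin{proof}
Use $2|\ph\,\ph^+\ph^-|\le|\ph|^2+|\ph^+|^2|\ph^-|^2$ together with \eqref{eq:gamma}. This gives
\[
\G w\ge B\xi\cdot\nabla w+\Es[w^++w^--w^+w^-]-w-\tfrac4NJw .
\]
The jumps of $w$ are at most $8/N$, and $\Gamma(w)\le\frac{16}NJw$.

Fix $t\le1$ and $\xi$, and let $m$ be the martingale part of $s\mapsto P_{t-s}w_s(\xi)$. Its bracket is at most $[m]=\frac{16}N\int_0^tP_{t-s}Jw_s\,\d s$. Put $\alpha=\eps N/32$. Since $e^y-1-y\le y^2$ for $|y|\le1$, the exponential supermartingale gives $\E\exp(-\alpha m_t-\alpha^2[m])\le1$. So $e_t=(-m_t-\alpha[m])_+$ has mean at most $1/\alpha$, and
\[
w_t\ge P_tw_0+\int_0^tP_{t-s}\Es\big[(1-\eps)(w_s^++w_s^-)-w_s^+w_s^-\big]\d s-e_t .
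\]
For $a,a'\in[0,1]$ we have
\[
(1-\eps)(a+a')-aa'\ge(1-6\eps)(a\wedge3\eps+a'\wedge3\eps).
\]
Both sides are bilinear on each of the four rectangles cut out by the value $3\eps$, so it suffices to check the corners.

Let $y_t=T_tg\le3\eps$ and $D_t=(y_t-w_t)_+$. Then $w_s\wedge3\eps\ge y_s-D_s$. Subtracting the inequality for $w$ from the equation for $y$, we get
\[
D_t\le\int_0^tP_{t-s}JD_s\,\d s+6\eps y_t+e_t .
\]
Take expectations, note that $y_t\le C\eps|\xi|^z$, and apply \eqref{eq:gron}.
\end{proof}

We apply this to a deterministic barrier $W$ with $0\le W\le C\eps(1\wedge|\xi|^z)$. Its relative deficit is
\[
\rho_t=\sup_{\xi:\,W(\xi)>0}\E\,(1-w_t/W)_+ .
\]
Let $g=w_t\wedge W$, and consider a point where $T_1W\ge W>0$. There
\[
(1-w_{t+1}/W)_+\le\frac{T_1(W-g)+(T_1g-w_{t+1})_+}{T_1W}.
\]
Since $\E(W-g)\le\rho_tW$, the Markov property and Lemma~\ref{lem:step} give at such a point
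\begin{equation}\label{eq:iter}
\E\,(1-w_{t+1}/W)_+\le\rho_t+C\,\frac{\eps^2|\xi|^z+1/(\eps N)}{T_1W}.
\end{equation}

In both applications below, we first run the system for the time $t_0$. We then multiply all velocities by $e^{2C_0L^2}$ and reset the clock. By Lemma~\ref{lem:start},
\begin{equation}\label{eq:init}
\P(w_0(\xi)<c_0)\le C/N\qquad\text{whenever }x\le C_0L^2 .
\end{equation}
This preparation changes the logarithm of the energy by $O(L^2)$.

\subsection{The case $p\le2$}
Let $\eps=L^{-15}$, $\ell=(L-50\log L)/p$ and $k=\pi/\ell$. Take $s$ and $H$ from Lemma~\ref{lem:osc} with $x_0=0$, and work in the frame $\beta_*-s$. Define
\[
W=\eps\,(H+kh_p)_+\,\one_{-\ell/2\le x\le3\ell/2}.
\]
Then $W$ vanishes unless $-C\le x\le\ell+C$, and $W\le C\eps(1\wedge|\xi|^p)$.

Starting from $\{W>0\}$, the kernel $T_1$ does not reach $x<-\ell/2$. We also have $T_1h_p=e^{sp}h_p$. So \eqref{eq:tail} with $y=3\ell/2$ gives, on $\{W>0\}$,
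\[
T_1W\ge W+\eps k(e^{sp}-1)h_p-C\eps e^{-p\ell/4}h_p\ge W+c\,\eps L^{-3}h_p .
\]
On the same set $h_p\ge cL^{50}/N$, so that $1/(\eps N)\le C\eps^2h_p$. By \eqref{eq:iter} and \eqref{eq:init},
\[
\rho_{t+1}\le\rho_t+CL^{-12},\qquad\rho_0\le C/N .
\]
At time $t=\lceil L^5\rceil$ we obtain $\rho_t\le CL^{-7}$.

Choose $\xi$ with $x=\ell/2$. With probability at least $1-CL^{-7}$,
\[
\av{|V_t|^2}\ge\frac{w_t(\xi)}{|\xi|^2}\ge\frac{W(\xi)}{2|\xi|^2}\ge c\,\eps .
\]
Lemma~\ref{lem:block} applies with $a_N=CL^2$, and gives $\lambda_N^-=\beta_*-s-CL^{-3}$. Finally,
\[
s=\frac{\pi^2p\,\Lambda''(p)}{2L^2}+O\Big(\frac{\log L}{L^3}\Big).
\]
This proves the lower bounds in Theorem~\ref{th:rate}(ii) and (iii).

\subsection{The case $p>2$}
Work in the frame $\beta$, and fix $0<\theta\le1$ with $2+\theta<p$. Let
\[
\eps=N^{-1/6},\qquad\ell=L/4,\qquad W=\eps\,(h_2-h_{2+\theta})_+ .
\]
Here $T_1h_2=h_2$ and $T_1h_{2+\theta}\le(1-c)h_{2+\theta}$. So on $\{W>0\}$,
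\[
T_1W\ge W+c\,\eps h_{2+\theta}\ge c'\eps h_2 .
\]
For $x\le\ell$, the error term in \eqref{eq:iter} is therefore at most $CN^{-1/6}$.

For $x>\ell$, choose an integer $j$ such that $-\log|j\xi|\in[\ell-1,\ell]$. The inequality $1-\cos ja\le j^2(1-\cos a)$ gives $w(\xi)\ge w(j\xi)/j^2$. On the other hand, $W(j\xi)/j^2\ge(1-Ce^{-\theta\ell})W(\xi)$. So the relative deficit at $\xi$ exceeds the one at $j\xi$ by at most $CN^{-\theta/4}$.

It follows that $\rho_t\le C(t+1)N^{-\theta/6}$ for integer $t$. Take $t=\lceil N^{\theta/12}\rceil$ and conclude as before. This gives $\lambda_N^-=\beta-CL^2N^{-\theta/12}$, and hence the lower bound in Theorem~\ref{th:rate}(i).

\section{Upper bounds on the heating rate}\label{sec:up}

Since $\av{V_t}=0$, identity \eqref{eq:bob} shows that $\E\av{(\xi\cdot V_t)^2}$ evolves by $T_t$. Hence $\E\av{|V_t|^2}\le Ce^{2\beta t}$. By the Borel--Cantelli lemma and \eqref{eq:heat}, $\lambda_N^+=\beta$ is always admissible. This completes the proof of Theorem~\ref{th:rate}(i) and (ii).

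For the rest of this section, $p<2$.

\subsection{Stopping the system}
Set
\[
\Theta=L^{20},\qquad x_*=\frac{L+\log\Theta}{p}+\frac{\log\Theta}{2-p},\qquad y_*=\frac{32}p\log L,\qquad k=\frac{\pi}{x_*+2y_*}.
\]
Take $s$ and $H$ from Lemma~\ref{lem:osc} with $x_0=-y_*$, and work in the frame $\beta_*-s$. Let $M_t=\av{|V_t|^p}$, so that $M_0\le1$, and let $\tau=\inf\{t:M_t\ge\Theta\}$.

Before time $\tau$, all speeds are at most $(N\Theta)^{1/p}$. Therefore
\begin{equation}\label{eq:energy}
\av{|V_t|^2}\le\Theta\,(N\Theta)^{(2-p)/p}=e^{(2-p)x_*}.
\end{equation}
Since the velocities are centered, we also have before $\tau$
\begin{equation}\label{eq:apriori}
|u|\le2,\qquad|u|\le C\Theta|\xi|^p,\qquad|u|\le e^{-(2-p)(x-x_*)}|\xi|^p .
\end{equation}
In particular, $|u|\le Ch_p$ outside the strip $\mathcal S=\{0<x<x_*\}$. Initially, $|u_0|\le2\wedge|\xi|^2$.

Our aim is to replace the factor $\Theta$ in \eqref{eq:apriori} by a much smaller one, in expectation. Define
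\[
Q_t=\E[\,|u_t|;\,t<\tau],\qquad R_t=\E[\Re u_t;\,t<\tau],\qquad I_t=\E[\,|\Im u_t|;\,t<\tau].
\]
Let $\widetilde T$ be the nonnegative kernel $T_1(\xi,\cdot)-\delta\,{\rm Unif}(a(\xi)\mathcal A)$ given by Lemma~\ref{lem:minor}.

\begin{Lem}\label{lem:three}
With $F_1=(\Theta|\xi|^p/N)^{1/2}$ and $F_2=\Theta^2|\xi|^{2p}$,
\[
Q_{t+1}\le T_1Q_t+CF_1,\qquad R_{t+1}\le T_1R_t+CF_2,\qquad I_{t+1}\le\widetilde TI_t+C(F_1+F_2).
\]
\end{Lem}

\begin{proof}
Write \eqref{eq:mild} starting from time $t$, on an interval of length at most $1$. Before $\tau$, we have $Jw\le C\Theta|\xi|^p$ and $|u^+u^-|\le CF_2$. So the martingale stopped at $\tau$ has $L^1$ norm at most $CF_1$.

The first inequality follows from \eqref{eq:gron} and
\[
|u^++u^--u^+u^-|=|u^++\ph^+u^-|\le|u^+|+|u^-| .
\]

For the second, fix $r\le1$ and apply optional stopping at $\tau$ to $r'\mapsto P_{r-r'}\Re u_{t+r'}(\xi)$. The martingale has mean zero. The process is nonnegative, so its value at $\tau$ can be discarded. Thus
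\[
R_{t+r}\le P_rR_t+\int_0^rP_{r-r'}JR_{t+r'}\,\d r'+CF_2 ,
\]
and \eqref{eq:gron} applies.

For the third, apply \eqref{eq:gron} to $\E[\,|u_{t+r}-T_ru_t|;\,t+r<\tau]$. At $r=1$ this quantity is at most $C(F_1+F_2)$. The function $\Im u_t$ is odd and the annulus is symmetric, so $T_1\Im u_t=\widetilde T\Im u_t$.
\end{proof}

\subsection{Damping of the imaginary part}
The subtracted uniform measure has $h_z$-mass at least $c\,h_z(\xi)$ for $z$ near $p$. Also $T_1h_z/h_z\to1$ as $z\to p$ and $s\to0$. We can therefore fix $0<\theta\le\min(p/2,2-p)$ such that, for large $N$,
\[
\widetilde Th_{p\pm\theta}\le(1-c)\,h_{p\pm\theta}.
\]
Put
\[
\Psi=\Theta^2\big(h_{p+\theta}+N^{-\theta/p}h_{p-\theta}\big)\asymp\Theta^2h_p\,\big(e^{-\theta x}+e^{\theta(x-L/p)}\big).
\]
For $0\le x\le L/p$ we have $F_1+F_2\le C\Psi$. For other values of $x$, \eqref{eq:apriori} gives $I_t\le C\Psi$ directly. Also $I_0\le C\Psi$. Since $\widetilde T\Psi\le(1-c)\Psi$, Lemma~\ref{lem:three} and induction yield
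\begin{equation}\label{eq:odd}
I_t\le C\Psi\qquad\text{for all integers }t\ge0 .
\end{equation}

We now join the two descriptions at $x_1=L/(2p)$, by setting
\[
U_t=Q_t\one_{x\le x_1}+R_t\one_{x>x_1}.
\]
Then $R_t\le U_t$ and $Q_t\le U_t+I_t\one_{x>x_1}$. For $x\le x_1$, \eqref{eq:odd} gives
\[
T_1(I_t\one_{x>x_1})\le C\Theta^2N^{-\theta/(2p)}h_p,\qquad F_1\le C\Theta N^{-1/4}h_p .
\]
For $x>x_1$ we have $F_2\le C\Theta^2N^{-1/2}h_p$. By Lemma~\ref{lem:three}, for large $N$ and everywhere,
\begin{equation}\label{eq:sub}
U_{t+1}\le T_1U_t+h_p .
\end{equation}

\subsection{Comparison on the strip}
On $\{-y_*/2\le x\le x_*+y_*/2\}$ we have $ch_p/L\le H\le Ch_p$. Starting from $\mathcal S$, the kernel $T_1$ does not reach $x<-y_*/2$. By \eqref{eq:tail} with $y=x_*+y_*/2$, we get on $\mathcal S$
\[
T_1(H\one_{\mathcal S})\le H+Ce^{-py_*/4}h_p\le(1+CL^{-7})H .
\]
Let $\alpha_t=\sup_{\mathcal S}U_t/H$, so that $\alpha_0\le CL$. Since $U_t\le Ch_p$ outside $\mathcal S$, inequality \eqref{eq:sub} gives
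\[
\alpha_{t+1}\le(1+CL^{-7})\alpha_t+CL .
\]
Hence $R_t\le CL^6h_p$ on $\mathcal S$, for all integers $t\le t_N:=\lceil L^5\rceil$.

Because $0<p<2$, we have $M_t=c_{p,d}\int\Re u_t(\xi)\,|\xi|^{-d-p}\,\d\xi$. By \eqref{eq:apriori}, the region outside $\mathcal S$ contributes at most $C$ before $\tau$. The strip has width $O(L)$ in the variable $x$. So
\[
\E[M_t;\,t<\tau]\le CL^7\qquad(t=0,1,\dots,t_N).
\]
Conservation of energy gives $|v'|^p+|v'_*|^p\le2(|v|^p+|v_*|^p)$, so $e^{-Ct}M_t$ is a supermartingale. The maximal inequality then gives $\P(t<\tau\le t+1)\le CL^7/\Theta$. Summing over $t$, we obtain $\P(\tau\le t_N)\le CL^{-8}$.

On $\{\tau>t_N\}$, \eqref{eq:energy} shows that $\log\av{|V_{t_N}|^2}\le CL$. By Lemma~\ref{lem:block} we can take $\lambda_N^+=\beta_*-s+CL^{-4}$. Since $k=\pi p/(L+O(\log L))$, Lemma~\ref{lem:osc} gives again
\[
s=\frac{\pi^2p\,\Lambda''(p)}{2L^2}+O\Big(\frac{\log L}{L^3}\Big).
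\]
Theorem~\ref{th:rate} is proved.\qed

\section{Steady states}\label{sec:steady}

We return to the original frame.

\subsection{Proof of Theorem~\ref{th:steady}(i)}
By stationarity, \eqref{eq:heat} and Theorem~\ref{th:rate}(i),
\begin{equation}\label{eq:stat}
\int\av{v\cdot Av}\,\d\pi_N\ge\beta-N^{-\kappa}.
\end{equation}
Fix $z$ with $2<z<\min(p,3,2+2\kappa)$. Then $\omega=(z\beta-\Lambda(z))/2$ is positive. With $\nu_z$ as in Lemma~\ref{lem:eig}, put
\[
S_z(v)=\int\av{|\xi\cdot v|^z}\,\nu_z(\d\xi)\asymp\av{|v|^z},
\]
and define $S_2$ in the same way. Identity \eqref{eq:bob} and the inequality
\[
|a+a'|^z\le|a|^z+|a'|^z+C\big(|a|^{z-1}|a'|+|a||a'|^{z-1}\big)
\]
give, on centered configurations,
\[
\G S_2=2\beta S_2,\qquad\G S_z\le\Lambda(z)S_z+CS_2^{z/2}.
\]
A collision of $i$ and $j$ changes $S_2$ by some $\Delta$ with $|\Delta|\le C(|v_i|^2+|v_j|^2)/N$. Since
\[
(S+\Delta)^{z/2}\le S^{z/2}+\tfrac z2S^{z/2-1}\Delta+2|\Delta|^{z/2},
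\]
we obtain $\G S_2^{z/2}\le z\beta S_2^{z/2}+CN^{1-z/2}S_z$.

Let $F=S_z+c_1N^{z/2-1}S_2^{z/2}$. For a small enough constant $c_1>0$, concavity of the logarithm gives
\[
\G\log F\le\frac{\G F}F\le z\beta-\frac{\omega S_z-CS_2^{z/2}}{F}.
\]
The function $\log F-\frac z2\log\av{|v|^2}$ is scale invariant, so its image under $\G$ has mean zero under $\pi_N$. Together with \eqref{eq:stat}, this yields
\[
\int\frac{\omega S_z-CS_2^{z/2}}{F}\,\d\pi_N\le zN^{-\kappa}.
\]
On $\SN$ we have $S_2\asymp1$ and $S_z\le CN^{z/2-1}$, so $F\asymp N^{z/2-1}$. Therefore
\[
\int S_z\,\d\pi_N\le C+CN^{z/2-1-\kappa}\le C' .
\]
\qed

\subsection{Proof of Theorem~\ref{th:steady}(ii)}
Fix $\eps>0$, and let $\mathcal K_N=\{v\in\SN:\av{1\wedge|v|^2}\ge\eps\}$. Write $\bar V$ for the thermostatted process. We claim that there is $t_\eps$ such that, for each fixed $t\ge t_\eps$,
\begin{equation}\label{eq:leave}
\sup_{V_0\in\mathcal K_N}\P(\bar V_t\in\mathcal K_N)\longrightarrow0\qquad(N\to\infty).
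\end{equation}

By tightness, it suffices to consider initial conditions in $\mathcal K_N$ whose empirical measures converge weakly to some $f_0$. This measure is centered, with energy in $[\eps,1]$. Let $f_t$ be the corresponding solution of \eqref{eq:boltz}. Subtract \eqref{eq:boltz} from \eqref{eq:mild} and argue as for \eqref{eq:gron}. This gives
\[
\E|\ph_t-\hat f_t|\le T_t|\ph_0-\hat f_0|+C_tN^{-1/2}\longrightarrow0\qquad\text{pointwise in }\xi .
\]
So the empirical measure of $V_t$ converges weakly to $f_t$, in probability.

By Lemmas~\ref{lem:minor} and~\ref{lem:eig}, the energy of $f_t$ is at least $2c\eps e^{2\beta t}$ for $t\ge1$. By lower semicontinuity, $\av{|V_t|^2}\ge c\eps e^{2\beta t}$ with probability tending to $1$. On the other hand,
\[
|1-\hat f_t|\le T_t|1-\hat f_0|\le Ce^{p\beta_*t}|\xi|^p .
\]
Averaging over $|\xi|\le1/r$ gives $\int(1\wedge|v/r|^2)\,\d f_t\le C(e^{\beta_*t}/r)^p$ for all $r>0$. Take $r^2=c\eps e^{2\beta t}$. With probability tending to $1$,
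\[
\av{1\wedge|\bar V_t|^2}\le C\eps^{-p/2}e^{-p(\beta-\beta_*)t}+\eps/2 .
\]
Since $\beta_*<\beta$, the right hand side is below $\eps$ for large $t$. This proves \eqref{eq:leave}.

Now start $\bar V$ from $\pi_N$ and fix an integer $m$. The events $\{\bar V_{jt_\eps}\in\mathcal K_N\}$, $1\le j\le m$, all have probability $\pi_N(\mathcal K_N)$. By \eqref{eq:leave}, their pairwise intersections have probability tending to $0$. Hence $\limsup_N\pi_N(\mathcal K_N)\le1/m$ for every $m$, which proves the convergence in probability.

The divergence of the moments of order $z>2$ then follows from $1=\av{|v|^2}\le r^2\av{1\wedge|v|^2}+r^{2-z}\av{|v|^z}$, valid for every $r\ge1$.\qed

\end{document}
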